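\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title{Noncommutative rank and blow-ups of size $n^{1/2+o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\mo}{\mathcal{O}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\im}{im}
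\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ncrk}{ncrk}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\val}{val}

\begin{document}

\begin{abstract}
We prove that in characteristic zero a linear matrix of noncommutative rank $n\ge2$ attains this rank on $d\times d$ matrices for every $d\ge C\sqrt n\,(\log n)^3$. This matches the lower bound of Derksen and Makam up to a power of $\log n$. Hence the degree needed to define the null cone of semi-invariants of $n\times n$ matrices is $n^{3/2+o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
A \emph{Kronecker module} $V$ consists of two finite dimensional vector spaces $V_0,V_1$ and linear maps $A_1,\dots,A_m\colon V_0\to V_1$. For a tuple $X=(X^1,\dots,X^m)$ of matrices of equal format we put
$$V(X):=A_1\otimes X^1+\dots+A_m\otimes X^m.$$
The family of the $V(X)$ with $X^i\in\Mat_d$ is called the $d$-th \emph{blow-up} of $V$. We put
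$$c(V):=\dim V_1-\dim V_0,\qquad \df V:=\max_{S\subset V}\bigl(-c(S)\bigr),$$
where $S$ runs over the submodules of $V$. The number $\ncrk V:=\dim V_0-\df V$ is the \emph{noncommutative rank} of $V$. It equals the rank of $\sum A_ix_i$ over the free skew field \cite{FR}. Every matrix in the $d$-th blow-up has rank at most $d\ncrk V$.

We call $V$ \emph{semistable of size $n$} if $\dim V_0=\dim V_1=\ncrk V=n$. These are the points of $\Mat_n^m$ outside the null cone for the action of $\SL_n\times\SL_n$. Let $\delta(n)$ be the least integer such that every semistable module of size $n$, with $m$ arbitrary, has an invertible matrix in its $d$-th blow-up for some $d\le\delta(n)$. Then $\gamma(n):=n\delta(n)$ is the least integer such that the invariants of degree at most $\gamma(n)$ define the null cone for all $m$ (see \cite[\S~1.2]{DM}).

Hrube\v{s} and Wigderson asked for a bound on $\delta(n)$ in \cite[Problem~4]{HW}. Using the regularity lemma of Ivanyos, Qiao and Subrahmanyam \cite{IQS}, Derksen and Makam obtained the first part of the next theorem. The second part comes from the Cayley--Hamilton theorem.

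\begin{theo}[{\cite[Theorems~1.8 and 1.10]{DM}}]\label{dm}
Let $n\ge2$. Over any infinite field we have the following.
\begin{itemize}
\item[(1)] If $V$ is semistable of size $n$ and $d\ge n-1$, then the $d$-th blow-up of $V$ contains an invertible matrix.
\item[(2)] $\delta(n)\ge\lfloor\sqrt{n+1}\rfloor$.
\end{itemize}
\end{theo}

Recently Iwamasa \cite{Iw} showed that $d\ge r$ suffices when all but one of the $A_i$ have rank at most $r$, and he recovered (1) from this. As far as we know, $n-1$ is the best bound in the literature for arbitrary $V$, and the growth of $\delta(n)$ between $\sqrt n$ and $n$ has been open. We show that in characteristic zero the correct exponent is $1/2$.

\subsection{Main results}
We work over $\C$. The results extend to every field of characteristic zero, since a module is defined over a finitely generated subfield. For a general tuple $X$ of $d\times d$ matrices we put
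$$k_d(V):=\dim\ker V(X),\qquad h_d(V):=k_d(V)-d\df V=d\ncrk V-\rk V(X).$$
We study the largest possible loss of rank
$$h(d,n):=\max\{h_d(V)\mid \ncrk V\le n\},$$
where $m$ is arbitrary. Our first estimate does not depend on $d$.

\begin{prop}\label{inpro1}
For all $d,n\ge1$ we have $h(d,n)\le n\lceil2\log(2n)\rceil$.
\end{prop}

The second one squares the ratio $h(d,n)/p^2$, up to a constant, at the cost of a bounded factor in $d$.

\begin{prop}\label{inpro2}
Let $p$ be a prime divisor of $d$ with $2n+h(d,n)<p^2$. Then for $\ell=4$ and $\ell=5$ we have
$$h(\ell d,n)\le \frac{15\,h(d,n)^2}{p^2}.$$
\end{prop}

Proposition~\ref{inpro1} is proved in the Appendix and Proposition~\ref{inpro2} in \S~\ref{subsec:3-5}. Iteration leads to our main theorem.

\begin{theo}\label{inmain}
There is an absolute constant $C$ such that for every $n\ge2$ we have the following.
\begin{itemize}
\item[(1)] $h(d,n)=0$ for some positive integer $d\le C\sqrt n\,(\log n)^{5/2}$.
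\item[(2)] $h(d,n)=0$ for every integer $d\ge C\sqrt n\,(\log n)^{3}$.
\end{itemize}
In particular
$$\lfloor\sqrt{n+1}\rfloor\le\delta(n)\le C\sqrt n\,(\log n)^{5/2},\qquad \gamma(n)=n^{3/2+o(1)}.$$
\end{theo}

The proof is completed in \S~\ref{subsec:3-6}. It gives a corresponding bound for semi-invariants of any quiver (Corollary~\ref{quiver}). We do not know whether the logarithmic factors are necessary. Our proof uses characteristic zero.

The method owes several ideas to earlier work. Division algebras were used to control ranks of blow-ups in \cite{IQS}. Iwamasa \cite[\S~2.3]{Iw} uses the fact that a nonzero map $u\mapsto\sum_{l=1}^r g_lug'_l$ on a central division algebra of degree $p$ has rank at least $p^2/r$. Lemma~\ref{unc} is a stronger inequality of this kind for certain algebras of prime degree. We derive it from Meshulam's extension \cite{Me} of Tao's uncertainty principle \cite{Ta}. Lemma~\ref{comp} is a tangent space argument in the spirit of \cite{AKZ,CM}, and Proposition~\ref{kempf} follows Kempf's method of optimal filtrations \cite{Ke}. The extremal filtration in \S~\ref{subsec:3-5} is analogous to the optimization of degrees of determinants in \cite{Hi}. The Appendix treats a version, for nodal curves, of Raynaud's problem \cite{Ra} on bundles all of whose twists have sections.

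Here is a plan of the paper. In \S~2 we prepare two tools. One compares the rank of a family of matrices with that of its blow-ups in the presence of a large symmetry. The other shows that certain linear relations are independent of parameters. In \S~3 we apply them to complexes of Kronecker modules and prove Main Theorem~\ref{inmain}. The Appendix is independent of \S~3, and its main input is the Loomis--Whitney inequality.\\

\noindent\textbf{Notation.}
Logarithms are natural unless a base is indicated. We write $H^\vee$ for the dual of a vector space $H$. A tuple of matrices is \emph{generic} over a field if its entries are algebraically independent over that field. The numbers $\df V$ and $k_d(V)$ do not change under extensions of algebraically closed fields, and $k_d(V)$ can be computed with a generic tuple. Matrices over a skew field act from the left on column vectors, so that kernels are right vector spaces.

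\section{Ranks of blow-ups}

\subsection{Kronecker modules}
Let $\Bbbk$ be an algebraically closed field of characteristic zero and $V$ a Kronecker module over $\Bbbk$. We have $c(S+S')+c(S\cap S')=c(S)+c(S')$ for submodules $S,S'$. Hence there is a smallest submodule $R=R(V)$ with $c(R)=-\df V$. It satisfies
\begin{equation}\label{minsub}
R_1=\sum_iA_iR_0,\quad \ncrk R=\dim R_1,\quad \df(V/R)=0,
\end{equation}
and $\ncrk V=\ncrk R+\ncrk(V/R)$.

\begin{lemm}\label{basic}
\begin{itemize}
\item[(1)] There is a semistable module $V'$ of size $\ncrk V$ with $h_d(V)\le h_d(V')$ for all $d$.
\item[(2)] We have $h(d,n)+h(d,n')\le h(d,n+n')$ and $h(d+d',n)\le h(d,n)+h(d',n)$.
\item[(3)] Let $q\ge\dim V_0$. Let $X$ be a tuple of $q\times q$ matrices over an extension field $\Omega$, generic over $\Bbbk$. Then $V(X)$ maps $R_0\otimes\Omega^q$ onto $R_1\otimes\Omega^q$, and $R_0$ is the smallest $\Bbbk$-subspace $Z\subset V_0$ with $\ker V(X)\subset Z\otimes\Omega^q$. This remains true when $X^1$ is replaced by the identity.
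\end{itemize}
\end{lemm}
\begin{proof}
(1) If $\df V>0$, replace $V_0$ by a hyperplane not containing $R_0$. This lowers $\df V$ by one and preserves $\ncrk V$. We repeat this until $\dim V_0=\ncrk V$. The number $\ncrk V=\min_S(\operatorname{codim}S_0+\dim S_1)$ is invariant under transposition, so we can shrink $V_1$ in the same way. The resulting $V'(X)$ is a submatrix of $V(X)$.

(2) Take direct sums of modules and direct sums of tuples, respectively.

(3) By (1) and Theorem~\ref{dm}~(1), $h_q$ vanishes on all submodules of $V$. For $R$ this gives the surjectivity. For the submodule $(Z,V_1)$ it shows that $\ker V(X)\subset Z\otimes\Omega^q$ if and only if $\df(Z,V_1)=\df V$, that is, $Z\supset R_0$. Multiplying all $X^i$ by $(X^1)^{-1}$ changes none of the ranks involved.
\end{proof}

\begin{lemm}\label{petri}
Let $I$ be a Kronecker module, and let $W$ and $W'$ be general tuples of $d\times d$ matrices. For any $q$ and any tuple $X$ in $\Mat_d\otimes\Mat_q$, the map
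$$\ker I(W)\otimes\Bbbk^q\to\coker I(W')\otimes\Bbbk^q$$
induced by $I(X)$ has rank at most $q\,h(d,\ncrk I)$.
\end{lemm}
\begin{proof}
Put $R=R(I)$. By (\ref{minsub}), the codimension of $\ker R(W)$ in $\ker I(W)$ is at most $k_d(I/R)=h_d(I/R)$. On $\ker R(W)\otimes\Bbbk^q$ the map factors through $\coker R(W')\otimes\Bbbk^q$, which has dimension $q\,h_d(R)$. Finally $h_d(R)+h_d(I/R)\le h(d,\ncrk I)$ by Lemma~\ref{basic}~(2).
\end{proof}

\subsection{Affine families with symmetry}
Let $T,O,O'$ be finite dimensional vector spaces over $\Bbbk$. We consider an affine map
$$M\colon T\to\Hom(O,O'),\qquad M(X)=M_0+M_1(X),$$
where $M_1$ is linear. For $X\in T\otimes\Mat_q$ we write $M(X):=M_0\otimes1+(M_1\otimes\mathrm{id})(X)$. Let $r_q$ be the maximal rank of $M(X)$ on $T\otimes\Mat_q$.

\begin{lemm}\label{comp}
There are a point $X_0\in T$ and a subspace $T_0\subset T$ of codimension at most $r_1$ such that, for every $q$, we have $\rk M(X)\le qr_1$ on $X_0\otimes1+T_0\otimes\Mat_q$.
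\end{lemm}
\begin{proof}
The pairs $(X,z)\in T\times O$ with $\rk M(X)=r_1$ and $M(X)z=0$ form a vector bundle $Y$ over an open subset of $T$. Its tangent space at $(X,z)$ is contained in
$$\{(\dot X,\dot z)\mid M(X)\dot z+M_1(\dot X)z=0\}.$$
This space has dimension at most $\dim Y$. So the two spaces coincide, and $M_1(T)z\subset\im M(X)$. Let $Y'$ be the closure of the image of $Y$ in $O$. By generic smoothness, on a dense open subset $Y^\circ\subset Y$ the differential of $Y\to Y'$ is surjective. Thus for $(X,z)\in Y^\circ$ the tangent space of $Y'$ at $z$ is $M(X)^{-1}(M_1(T)z)$.

We fix $(X_0,z)\in Y^\circ$, denote this tangent space by $Z$, and put
$$Z':=M_1(T)z,\qquad T_0:=\{\dot X\in T\mid M_1(\dot X)z=0\}.$$
Then $\operatorname{codim}T_0=\dim Z'\le r_1$ and $\operatorname{codim}Z+\dim Z'=r_1$. For general $X\in X_0+T_0$ the pair $(X,z)$ lies in $Y^\circ$, and hence $M(X)Z\subset Z'$. Therefore $M(X_0)$ and all elements of $M_1(T_0)$ map $Z$ into $Z'$. So the matrices in the statement map $Z\otimes\Bbbk^q$ into $Z'\otimes\Bbbk^q$.
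\end{proof}

\begin{prop}\label{kempf}
Let a group $G$ act on the field $\Bbbk$, and semilinearly on $T$, $O$ and $O'$, so that $M(gX)=gM(X)g^{-1}$. Assume that the dimension of every $G$-stable subspace of $T$ is divisible by an integer $\Delta\ge1$. Then for every $q$ we have
$$r_q-qr_1\le r_1r_q/\Delta.$$
\end{prop}
\begin{proof}
Put $\mu:=r_q-qr_1$ and assume $\mu>0$. The minors of order $r_q$ of $M(X)$ span a nonzero $G$-stable space of polynomials on $T\otimes\Mat_q$. Let $e\le r_q$ be their maximal degree and $\M\ne0$ the space of their homogeneous parts of degree $e$. It is also $G$-stable. By Lemma~\ref{comp} each minor vanishes to order at least $\mu$ along $X_0\otimes1+T_0\otimes\Mat_q$. A translation does not change the part of degree $e$. Hence
\begin{equation}\label{order}
\text{every element of $\M$ vanishes to order at least $\mu$ along $T_0\otimes\Mat_q$.}
\end{equation}

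A \emph{weighting} $\lambda$ is a basis of $T^\vee$ with a nonnegative real weight for each basis vector. We identify weightings which define the same decreasing filtration of $T^\vee$. Let $|\lambda|^2$ be the sum of the squares of the weights. A weighting assigns weights to the coordinates on $T\otimes\Mat_q$. Let $\nu(\lambda)$ be the least weight of a monomial occurring in an element of $\M$. Both numbers depend only on the filtration.

For a fixed basis, $\nu$ is a minimum of linear functions of the weights, and only finitely many such minima arise as the basis varies. So $\nu(\lambda)-|\lambda|^2/2$ attains a maximum. Any two filtrations are split by a common basis, and in that basis this function is strictly concave. Hence the maximizer $\lambda^*$ is unique, and thus $G$-stable.

Let $a$ be the largest weight of $\lambda^*$. Its multiplicity is the dimension of a nonzero $G$-stable subspace of $T^\vee$, so it is at least $\Delta$. Maximality along the ray through $\lambda^*$ gives $|\lambda^*|^2=\nu(\lambda^*)$. Thus $\Delta a^2\le\nu(\lambda^*)\le ea$, and $a\le r_q/\Delta$.

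Now let $\lambda$ have weight $1$ on $T_0^\perp$ and weight $0$ on a complement. We write $\lambda$ and $\lambda^*$ in a common basis. For $\e>0$ we have $\nu(\lambda^*+\e\lambda)\ge\nu(\lambda^*)+\e\nu(\lambda)$. Using maximality and letting $\e\to0$, we get $\nu(\lambda)\le\langle\lambda,\lambda^*\rangle\le ar_1$. On the other hand $\nu(\lambda)\ge\mu$ by (\ref{order}).
\end{proof}

\subsection{Division algebras of prime degree}\label{subsec:2-3}
We fix a prime $p$, an integer $q\ge1$, and a finitely generated field $L_0\subset\C$ containing primitive roots of unity $\zeta_p$ and $\zeta_q$. Let $\mathbf c^+,\mathbf c^-,\mathbf c^0$ be disjoint finite sets of indeterminates, and put $\kappa:=L_0(\mathbf c^+,\mathbf c^-,\mathbf c^0)$. We consider the $\kappa$-algebra with generators $x,y,x',y',\xi,\eta$ and relations
$$yx=\zeta_pxy,\qquad y'x'=\zeta_qx'y',$$
all other pairs of generators commuting. Its skew field of fractions $\F$ has degree $pq$ over its center. We define subfields
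$$L:=L_0(x^p,y^p,\xi^p,\eta^p),\qquad K^\pm:=L(\mathbf c^\pm),\qquad K:=L(\mathbf c^+,\mathbf c^-)$$
and sets of monomials
$$\Gamma^+:=\{x^iy^j\mid0\le i,j<p\},\qquad\Gamma^-:=\{(\xi x)^i(\eta y)^j\mid0\le i,j<p\}.$$
Let $D^\pm$ be the $K^\pm$-span and $D_K^\pm$ the $K$-span of $\Gamma^\pm$. These are central division algebras of degree $p$. The algebra $D_K^-\otimes_K(D_K^+)^{\mathrm{op}}$ is a division algebra of degree $p^2$. Indeed, $x^p,y^p,(\xi x)^p,(\eta y)^p$ are algebraically independent generators of $K$ over $L_0(\mathbf c^+,\mathbf c^-)$, so it is the skew field of fractions of a quantum polynomial ring in four variables.

We use the following case of Meshulam's inequality.

\begin{theo}[{\cite{Me}}]\label{mesh}
Let $\phi$ be a nonzero complex function on $(\Z/p\Z)^2$ whose support has at most $s\le p$ elements. Then the support of its Fourier transform has at least $p(p+1-s)$ elements.
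\end{theo}

In the next two lemmas $r$ and $s$ are positive integers with
\begin{equation}\label{rs}
s\le p,\qquad r<p(p+1-s).
\end{equation}
Both lemmas also hold, with the same proofs, when the signs are exchanged.

\begin{lemm}\label{unc}
Let $\Phi\colon\Gamma^-\to\F$ have the form $\Phi(\gamma)=\sum_{l=1}^rg_l\gamma g'_l$ with $g_l,g_l'\in\F$. If the values of $\Phi$ lie in a left $D_K^+$-subspace of $\F$ of dimension at most $s$, then $\Phi=0$.
\end{lemm}
\begin{proof}
The lexicographically least exponent in the six generators defines a valuation $\val\colon\F^\times\to\Z^6$. An element $f$ with $\val f\ge\mu$ has a coefficient $[f]_\mu\in\kappa$. It is $\kappa$-linear in $f$, and it is nonzero exactly when $\val f=\mu$. Elements whose valuations are distinct modulo the value group of a skew subfield are left linearly independent over that subfield.

Let $\F'$ be the skew subfield generated by $\kappa$ and $x^p,y^p,x',y',\xi,\eta$. It commutes with $\Gamma^-$, and $\F=\bigoplus_{\beta\in\Gamma^-}\beta\F'$. The valuations of the elements of $\Gamma^-$ are distinct modulo the value group of $\F'$, as the exponents of $x,y$ show. They are also distinct modulo the value group of $D_K^+$, because $K$ involves only $p$-th powers of $\xi$ and $\eta$.

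Expanding the $g_l$ we obtain $\Phi(\gamma)=\sum_{\beta}\beta\gamma u_\beta$ with $u_\beta\in\sum_l\F'g_l'$. Hence
$$\gamma^{-1}\Phi(\gamma)=\sum_{\beta\in\Gamma^-}\zeta_p^{\langle\beta,\gamma\rangle}\beta u_\beta,$$
where $\langle\ ,\ \rangle$ is a nondegenerate pairing on $\Gamma^-\cong(\Z/p\Z)^2$. Suppose $\Phi\ne0$, and let $\mu$ be the least valuation of the $\beta u_\beta$. Then $\psi(\beta):=[\beta u_\beta]_\mu$ is a nonzero function with Fourier transform $\phi(\gamma)=[\gamma^{-1}\Phi(\gamma)]_\mu$.

The $u_\beta$ with $\psi(\beta)\ne0$ have valuations $\mu-\val\beta$. They are therefore independent over $\F'$, and there are at most $r$ of them. The $\Phi(\gamma)$ with $\phi(\gamma)\ne0$ have valuations $\mu+\val\gamma$. They are independent over $D_K^+$, and there are at most $s$ of them. As $\kappa$ embeds in $\C$, this contradicts Theorem~\ref{mesh} and (\ref{rs}).
\end{proof}

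For $c\in\mathbf c^\pm$ we extend $\partial/\partial c$ to the derivation of $\F$ which kills the six generators.

\begin{lemm}\label{desc}
Let $N$ be a matrix over $\F$, and let $\{\Theta\}$ be a set of matrices over $D^+$ of equal format, with as many columns as $N$. We assume the following.
\begin{itemize}
\item[(i)] The set $\mathbf c^-$ is a union of families $(c_\gamma)_{\gamma\in\Gamma^-}$. For each family there is a matrix $B$ over $L_0$ of rank at most $r$ with $\partial N/\partial c_\gamma=\gamma B$ for all $\gamma$.
\item[(ii)] Each space $\Theta\ker N$ is spanned by vectors whose entries span a left $D_K^+$-space of dimension at most $s$.
\end{itemize}
Then the space of rows $\lambda$ over $D_K^+$ with $\lambda\Theta\ker N=0$ for all $\Theta$ has a basis of rows over $D^+$.
\end{lemm}
\begin{proof}
Let $\lambda$ be such a row, and let $u=\Theta v$ with $Nv=0$ be one of the vectors in (ii). Since $\lambda\Theta$ kills $\ker N$, we have $\lambda\Theta=wN$ for a row $w$ over $\F$. We fix a family in (i) and put $\partial_\gamma=\partial/\partial c_\gamma$. We have $\partial_\gamma\Theta=0$. Differentiating $\lambda\Theta v=0$ and $Nv=0$ gives
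$$(\partial_\gamma\lambda)u=-wN\,\partial_\gamma v=w\,\gamma B\,v.$$
As a function of $\gamma$, the right hand side has the form required in Lemma~\ref{unc}. The left hand side lies in the left $D_K^+$-span of the entries of $u$. So both sides vanish.

Thus our space of rows is stable under $\partial/\partial c$ for all $c\in\mathbf c^-$. These derivations must kill its reduced echelon basis, which therefore has entries in $D^+$.
\end{proof}

\section{Proof of Main Theorem~\ref{inmain}}

Until the end of \S~\ref{subsec:3-5} we fix $n,d,p,\ell$ as in Proposition~\ref{inpro2}. We write $d=bp$ and $\tau:=h(d,n)$.

\subsection{Complexes of Kronecker modules}
Let $Q=(Q_j,f_j\colon Q_j\to Q_{j+1})_{j\in\Z}$ be a bounded complex of Kronecker modules, and put $I_j:=\im f_j\subset Q_{j+1}$. We take tuples $W_j$ and $X_j$ of $d\times d$ matrices which depend only on $j$ modulo $\ell$. They define a linear map
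$$N_Q\colon\bigoplus_jQ_{j,0}\otimes\C^d\to\bigoplus_jQ_{j,1}\otimes\C^d,\qquad (N_Qv)_j=Q_j(W_j)v_j+I_{j-1}(X_{j-1})f_{j-1}v_{j-1}.$$
We denote by $k(Q)$ the dimension of $\ker N_Q$ for general tuples.

By a \emph{filtration} of $V$ we mean an increasing sequence $S=(S_j)_{j\in\Z}$ of submodules with $S_j=0$ for $j\ll0$ and $S_j=V$ for $j\gg0$. It gives a complex with $Q_j=S_j/S_{j-2}$ and $I_j=S_j/S_{j-1}$.

\begin{lemm}\label{degen}
For the complex $Q$ of a filtration of $V$ we have
$$k_{\ell d}(V)\le\ell\Bigl(k(Q)-\sum_jk_d(I_j)\Bigr).$$
\end{lemm}
\begin{proof}
We split the filtration as a filtration of vector spaces and write $A_i=\sum_{r\ge0}A_i^{(r)}$, where $A_i^{(r)}$ lowers $j$ by $r$. For $t\ne0$ the module $V^t$ with maps $\sum_rt^rA_i^{(r)}$ is isomorphic to $V$. On $\bigoplus_{a\in\Z/\ell\Z}\C^d$, let $W$ be the block diagonal tuple with general blocks $W_a$. Let $X$ be the tuple which sends the summand $a$ to the summand $a+1$ by a general $X_a$. Then $V^t(W+tX)=B_0+tB_1+O(t^2)$, where
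$$B_0=\sum_iA_i^{(0)}\otimes W^i,\qquad B_1=\sum_i\bigl(A_i^{(1)}\otimes W^i+A_i^{(0)}\otimes X^i\bigr).$$
Every vector $z$ in the limit of the kernels for $t\to0$ satisfies $B_0z=0$ and $B_1z\in\im B_0$. Hence
$$k_{\ell d}(V)\le\dim\ker\begin{pmatrix}B_0&0\\B_1&B_0\end{pmatrix}-\dim\ker B_0.$$
We have $\dim\ker B_0=\ell\sum_jk_d(I_j)$. The block matrix acts on pairs $(z,z')$ with components $z_{j,a},z'_{j,a}\in I_{j,0}\otimes\C^d$. We regard $(z_{j,a},z'_{j-1,a})$ as an element of $Q_{j,0}\otimes\C^d$. Then the block matrix decomposes according to $a-j\in\Z/\ell\Z$, and each summand is $N_Q$ with the tuples renumbered cyclically. So its kernel has dimension $\ell k(Q)$.
\end{proof}

\begin{defi}
A \emph{cut set} $\J\subset\Z$ is a union of two residue classes modulo $\ell$ whose difference is not $0$ or $\pm1$. For submodules $U_j\subset I_j$ $(j\in\J)$, the complex $Q^U$ is obtained from $Q$ by replacing $Q_j$ with $f_j^{-1}(U_j)$ and $Q_{j+1}$ with $Q_{j+1}/U_j$ for all $j\in\J$.
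\end{defi}

In $Q^U$ the differentials with index in $\J$ vanish, and the images $I_j$ with $j\notin\J$ are unchanged. The next three subsections prove the following proposition.

\begin{prop}\label{cut}
Assume $\sum_j\dim Q_{j,0}\le2n$ and $\sum_j\dim I_{j,0}\le n$. For every cut set $\J$ there are submodules $U_j\subset I_j$ $(j\in\J)$ such that
$$k(Q)\le k(Q^U)-d\sum_{j\in\J}c(U_j)+\tau^2/p^2.$$
\end{prop}

\subsection{An affine family of small rank}
We use \S~\ref{subsec:2-3} with $q:=2nd$, choosing $L_0$ so that $Q$ is defined over it. We fix an embedding $L\to\C$ over $L_0$. Let $\Omega$ be an algebraic closure of the center of $\F$, and let $\overline L\subset\Kb$ be the algebraic closures of $L$ and $K$ in $\Omega$. Note that $\xi,\eta\in\overline L$. We represent $x,y$ by $p\times p$ matrices over $\overline L$, and $x',y'$ by $q\times q$ matrices algebraic over $L_0(x'^q,y'^q)$. This gives compatible identifications
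$$D_K^\pm\otimes_K\Kb=\Mat_p(\Kb),\qquad \F\otimes\Omega=\Mat_p(\Omega)\otimes\Mat_q(\Omega),$$
where $\F\otimes\Omega$ is formed over the center of $\F$.

We divide $\Z$ into intervals, called \emph{blocks}, by separating $j$ from $j+1$ for each $j\in\J$. Every block has at least two elements. We give the blocks alternating signs. Then the sign of $j$ depends only on $j$ modulo $\ell$.

For $j$ of sign $\pm$ we take $W_j$, and also $X_j$ if $j\notin\J$, to be tuples in $\Mat_b(D^\pm)\subset\Mat_d(\Kb)$, periodic in $j$. Each of their entries is a sum $\sum_{\gamma\in\Gamma^\pm}c_\gamma\gamma$ with its own family of indeterminates. These families make up $\mathbf c^\pm$. Taken together, these tuples are generic over $\overline L$. The two tuples $X_j$ with $j\in\J$ remain variable. They form a point $X$ of
$$T:=\Mat_d(\Kb)^m\oplus\Mat_d(\Kb)^m.$$

Put $E:=\Kb^d$, and for $i=0,1$ put
$$\cQ_i:=\bigoplus_{j\in\Z}Q_{j,i}\otimes E,\qquad\I_i:=\bigoplus_{j\in\J}I_{j,i}\otimes E.$$
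We regard $\I_1$ as a subspace of $\cQ_1$, and define $f\colon\cQ_0\to\I_0$ by $f(v)=(f_jv_j)_{j\in\J}$. Then $N_Q$ takes the form
$$N(X)=N_0+P(X)f,\qquad P(X):=\bigoplus_{j\in\J}I_j(X_j)\colon\I_0\to\I_1.$$

We assign the $j$-th summand of $\I_0$ to the block of $j$, and the $j$-th summand of $\I_1$ to the block of $j+1$. For each of our four spaces, the part belonging to a block of sign $\pm$ has the form $H\otimes_{D^\pm}\Kb^p$ with a right $D^\pm$-space $H$. We call a subspace, a quotient or a linear map \emph{rational} if it comes from such an object over $D^\pm$ in each block. We call it \emph{$K$-rational} if it comes from one over $D_K^\pm$. The maps $N_0$ and $f$ are rational. Hence so are
$$\Lambda:=N_0^{-1}(\I_1),\qquad O:=f(\Lambda),\qquad O':=\I_1/N_0(\Lambda\cap\ker f),$$
and the projection $\pi\colon\I_1\to O'$. We define $M(X)\colon O\to O'$ by
$$M(X)f(v):=\pi N(X)v\qquad(v\in\Lambda).$$
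Then $M(X)=M_0+\pi P(X)$ with a rational map $M_0$.

These formulas extend to $X\in T\otimes\Mat_q$. The definitions give an exact sequence
\begin{equation}\label{kers}
0\to(\ker N_0\cap\ker f)\otimes\Kb^q\to\ker N(X)\xrightarrow{\ f\ }\ker M(X)\to0,
\end{equation}
and likewise with $1$ in place of $q$. Let $r_1$ and $r_q$ be the maximal ranks of $M(X)$ on $T$ and $T\otimes\Mat_q$. Let $n_q$ be the dimension of $\ker N(X)$ for general $X\in T\otimes\Mat_q$.

\begin{lemm}\label{small}
We have $r_1\le\tau$ and $r_q\le q\tau$.
\end{lemm}
\begin{proof}
Put $\tau_j:=h(d,\dim I_{j,0})$. Then $\sum_j\tau_j\le\tau$ by Lemma~\ref{basic}~(2). For $v\in\Lambda$ and any $j$ we have $Q_j(W_j)v_j\in I_{j-1,1}\otimes E$. Applying $f_j$ we get $f_jv_j\in\ker I_j(W_j)$.

For $j\in\J$, the subspace $I_{j,0}\otimes E\subset Q_{j+1,0}\otimes E$ lies in $\Lambda\cap\ker f$. So $\pi$ kills the image of $I_j(W_{j+1})$. By Lemma~\ref{petri}, the rank of $\pi P(X)$ on $O\otimes\Kb^q$ is at most $q\sum_{j\in\J}\tau_j$, and likewise with $1$ in place of $q$.

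To bound the rank of $M_0$ we consider the map
$$\Lambda\to\bigoplus_{i\in\J+1}\coker I_i(W_{i+1}),\qquad v\mapsto\bigl(I_i(X_i)f_iv_i\bigr)_i.$$
Its rank is at most $\sum_{i\in\J+1}\tau_i$, again by Lemma~\ref{petri}. Let $v$ be in its kernel. For $i\in\J+1$ choose $z_i\in I_{i,0}\otimes E$ with $I_i(X_i)f_iv_i+I_i(W_{i+1})z_i=0$. Define $v'$ by $v'_i=v_i$ and $v'_{i+1}=z_i$ for these $i$, with all other components zero. Since $f_{i+1}z_i=0$, we have $f(v')=0$ and $N_0v'=N_0v$. Thus $M_0f(v)=0$, and we get $\rk M_0\le\sum_{i\in\J+1}\tau_i$. The lemma follows because $\J$ and $\J+1$ are disjoint.
\end{proof}

Let $G$ be the group of triples $(\sigma,u^+,u^-)$, where $\sigma\in\Gal(\Kb/K)$ and $u^\pm$ is a $\sigma$-semilinear automorphism of $\Kb^p$ commuting with $D_K^\pm$. By the Skolem--Noether theorem it is an extension of $\Gal(\Kb/K)$ by $\Kb^\times\times\Kb^\times$. It acts through $u^\pm$ on the parts of sign $\pm$ of our spaces, and rational maps are equivariant. On $X_j$, for $j\in\J$ of sign $\pm$, we let it act by $X_j\mapsto u^\mp X_j(u^\pm)^{-1}$. Then $M(gX)=gM(X)g^{-1}$.

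We recall the form of Galois descent that we need. Let $D$ be a central division algebra over $K$, $H$ a right $D$-space, and $E_D$ the simple $D\otimes_K\Kb$-module. Suppose that a group acts on $E_D$ semilinearly, commutes with $D$, and surjects onto $\Gal(\Kb/K)$. Then each stable subspace of $H\otimes_DE_D$ comes from a $D$-subspace of $H$. Indeed, by Morita equivalence it corresponds to a Galois stable submodule of $H\otimes_K\Kb$.

\begin{lemm}\label{error}
We have $k(Q)\le n_q/q+\tau^2/p^2$.
\end{lemm}
\begin{proof}
The torus $\Kb^\times\times\Kb^\times$ acts on the two summands of $T$ by different characters. So a $G$-stable subspace of $T$ is a direct sum of two stable subspaces. We apply descent to the division algebra $D_K^-\otimes_K(D_K^+)^{\mathrm{op}}$ and to its opposite, whose simple module is $\Mat_p(\Kb)$. It shows that both dimensions are divisible by $p^2$. By (\ref{kers}), Proposition~\ref{kempf} and Lemma~\ref{small} we get
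$$q\,k(Q)-n_q=r_q-qr_1\le q\tau^2/p^2.\qedhere$$
\end{proof}

\subsection{Rationality of the minimal submodule}
We regard $(O,O')$ as a Kronecker module over $\Kb$, with the maps $M_0$ and $\pi P(Y)$ for $Y$ in a basis of $T$. Let $(Z,Z')$ be its submodule $R(O,O')$.

From now on $X$ denotes a pair of tuples in $\Mat_b(\F)$. Each entry is a linear combination of the monomials $x^iy^jx'^{i'}y'^{j'}$, where $0\le i,j<p$ and $0\le i',j'<q$, with its own indeterminate coefficients. These coefficients make up $\mathbf c^0$. Thus $X$ is an $\Omega$-valued point of $T\otimes\Mat_q$ which is generic over $\Kb$. By Lemma~\ref{basic}~(3) we have
\begin{equation}\label{onto}
\ker M(X)\subset Z\otimes\Omega^q,\qquad M(X)(Z\otimes\Omega^q)=Z'\otimes\Omega^q.
\end{equation}
By the same lemma, every $\Kb$-linear map $\varphi$ defined on $O$ satisfies
\begin{equation}\label{test}
\varphi(Z)=0\iff(\varphi\otimes1)\bigl(\ker M(X)\bigr)=0.
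\end{equation}
From (\ref{onto}) we get $\dim Z'\le r_q/q\le\tau$. The map $O\to O'/\pi P(T)Z$ induced by $M_0$ kills $\ker M(X)$, so it kills $Z$ by (\ref{test}). With (\ref{minsub}) this gives
\begin{equation}\label{zprime}
Z'=\pi P(T)Z.
\end{equation}

\begin{lemm}\label{rational}
The subspaces $Z$ and $Z'$ are rational.
\end{lemm}
\begin{proof}
Being canonical, $(Z,Z')$ is stable under $G$. Number the blocks consecutively, and let $t\in\Kb^\times$ act by $t^a$ on the $a$-th block. This action fixes $M_0$ and multiplies each $\pi P(Y)$ by $t$. So it also preserves $(Z,Z')$. Hence $Z$ and $Z'$ are direct sums over the blocks, and by descent they are $K$-rational. It remains to prove that the rows over $D_K^\pm$ which annihilate their parts of sign $\pm$ have bases over $D^\pm$. We treat the sign $+$, the other being symmetric.

We apply Lemma~\ref{desc} to $N=N(X)$, viewed as a matrix over $\F$, with $r:=2n$ and $s:=\lfloor\tau/p\rfloor+1$. Condition (\ref{rs}) holds, since $\tau<p^2$ and $p(p+1-s)\ge p^2-\tau>2n$. Each family $(c_\gamma)$ belongs to one entry of one of our tuples. This entry occurs in $N$ with a coefficient matrix $B$ over $L_0$ of rank at most $\sum_j\dim Q_{j,0}\le2n$. So assumption (i) holds.

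For $Z$, let $\Theta$ be $f$ followed by the projection onto the part of $\I_0$ of sign $+$. By (\ref{kers}) and (\ref{test}), a row $\lambda$ over $D_K^+$ annihilates $Z$ if and only if $\lambda\Theta\ker N=0$. In bases over $D^\pm$ of the spaces underlying $O$ and $O'$, the map $M(X)$ is a matrix over $\F$ of rank $r_q/(pq)\le\tau/p$. Its kernel $f(\ker N)$ is therefore spanned by vectors with at most $s$ nonzero coordinates. The entries of the corresponding vectors of $\Theta\ker N$ are left $D^+$-linear combinations of these coordinates. So assumption (ii) holds.

For $Z'$, let $\Theta$ run over the maps $\pi P(Y)f$ followed by the projection onto the part of $O'$ of sign $+$. Here $Y$ runs over the pairs of tuples of $b\times b$ matrices with entries in $\Gamma^+\cup\{0\}$. These $\Theta$ are matrices over $D^+$, and these $Y$ span $T$. By (\ref{test}) and (\ref{zprime}), a row $\lambda$ annihilates $Z'$ if and only if $\lambda\Theta\ker N=0$ for all $\Theta$. The part of $Z'$ of sign $+$ comes from a $D_K^+$-space of dimension at most $\tau/p$, and $\Theta\ker N$ lies in the right $\F$-span of this space. So (ii) holds in this case too.
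\end{proof}

\subsection{Construction of the submodules $U_j$}
We finish the proof of Proposition~\ref{cut}. By Lemma~\ref{rational} we have $Z=\bigoplus_{j\in\J}Z_j\otimes_{D^\pm}\Kb^p$, where $\pm$ is the sign of $j$ and $Z_j$ is a $D^\pm$-subspace of $I_{j,0}\otimes(D^\pm)^b$. We regard $I_j$ as a module over $L$. Let $U_{j,0}$ be the smallest $L$-subspace of $I_{j,0}$ with $Z_j\subset U_{j,0}\otimes_L(D^\pm)^b$, and put $U_{j,1}:=\sum_iA_iU_{j,0}$. This is a submodule defined over $L\subset\C$. We put $\U_i:=\bigoplus_{j\in\J}U_{j,i}\otimes E\subset\I_i$.

\begin{lemm}\label{const}
We have $Z\subset\U_0$ and $\pi(\U_1)\subset Z'$.
\end{lemm}
\begin{proof}
The first inclusion holds by definition. For the second, let $j\in\J$ have sign $+$, say. The subspace $\pi^{-1}(Z')\cap(I_{j,1}\otimes E)$ is rational. So it is defined by rows $w=(w_1,\dots,w_b)$ with $w_a\in I_{j,1}^\vee\otimes_LD^-$. Let $z=(z_1,\dots,z_b)\in Z_j$. By (\ref{zprime}) we have $w\,I_j(Y)z=0$ for every tuple $Y$ in $\Mat_d(\Kb)$.

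Take for $Y$ a tuple with a single nonzero $p\times p$ block. A map $u\mapsto\sum g_lug'_l$ on $\Mat_p(\Kb)$ vanishes only if $\sum g_l\otimes g_l'=0$. Hence for all $a,a',i$ the contraction $w_aA_iz_{a'}\in D^-\otimes_LD^+$ maps to zero in $\Mat_p(\Kb)\otimes_{\Kb}\Mat_p(\Kb)$. This map is injective, because $\Gamma^\pm$ are bases of $\Mat_p(\Kb)$ and the fields $K^-$ and $K^+$ are linearly disjoint over $L$. Thus $w_aA_iz_{a'}=0$.

The coefficients of the $z_{a'}$ in an $L$-basis of $D^+$ span $U_{j,0}$. So every $w_a$ annihilates $U_{j,1}$.
\end{proof}

We consider the space
$$H:=\{v\in\cQ_0\mid f(v)\in\U_0,\ N_0v\in\U_1\}.$$
The natural map $H\to\ker N_{Q^U}$ is surjective, and its kernel is the sum of the subspaces $U_{j,0}\otimes E\subset Q_{j+1,0}\otimes E$. The tuples occurring in $N_{Q^U}$ are generic over $\overline L$, and $Q^U$ is defined over $L$. Hence $\dim H=k(Q^U)+\dim\U_0$.

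The map $N(X)$ sends $H\otimes\Omega^q$ into $\U_1\otimes\Omega^q$. By (\ref{onto}) and Lemma~\ref{const}, a vector $v\in\ker N(X)$ satisfies $f(v)\in\U_0\otimes\Omega^q$. Since $N_0v=-P(X)f(v)$, it lies in $H\otimes\Omega^q$.

Next let $u\in\U_1\otimes\Omega^q$. By Lemma~\ref{const} and (\ref{onto}) there is $z\in Z\otimes\Omega^q$ with $M(X)z=\pi u$. We choose $v\in\Lambda\otimes\Omega^q$ with $f(v)=z$. After adding an element of $(\Lambda\cap\ker f)\otimes\Omega^q$ to $v$, we have $N(X)v=u$. Then $N_0v=u-P(X)z$, and so $v\in H\otimes\Omega^q$.

We have obtained an exact sequence
$$0\to\ker N(X)\to H\otimes\Omega^q\to\U_1\otimes\Omega^q\to0.$$
It gives $n_q/q=k(Q^U)-d\sum_{j\in\J}c(U_j)$. With Lemma~\ref{error} this proves Proposition~\ref{cut}.

\subsection{Extremal filtrations}\label{subsec:3-5}
We now prove Proposition~\ref{inpro2}. By Lemma~\ref{basic}~(1) it suffices to bound $k_{\ell d}(V)$ for a semistable module $V$ of size at most $n$. For a filtration $S$ of $V$ we put
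$$\Psi(S):=\sum_jk_d(S_j/S_{j-1})-d\sum_jc(S_j).$$
Both sums are finite because $c(V)=0$. By semistability $c(S_j)\ge0$, so $\Psi(S)$ is an integer not exceeding $dn$. We choose $S$ with $\Psi(S)$ maximal, and denote its complex by $Q$.

The complex $Q$ satisfies the assumptions of Proposition~\ref{cut}, and they are preserved in passing to $Q^U$. We apply the proposition successively with the residue classes $\{0,2\}$ and $\{1,3\}$. If $\ell=5$ we apply it once more with $\{2,4\}$. In that last step the images with index congruent to $2$ are already zero.

In this way we get a submodule $U_j\subset I_j=S_j/S_{j-1}$ for every $j\in\Z$. We write $U_j=S'_j/S_{j-1}$. Then $S'$ is a filtration of $V$, and the final complex has terms $S_j'/S_{j-1}'$ and zero differentials. Since $c(U_j)=c(S'_j)-c(S_{j-1})$, we have
\begin{align*}
k(Q)&\le\sum_jk_d(S'_j/S'_{j-1})-d\sum_jc(U_j)+3\tau^2/p^2\\
&=\Psi(S')-\Psi(S)+\sum_jk_d(I_j)+3\tau^2/p^2.
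\end{align*}
As $\Psi(S')\le\Psi(S)$, Lemma~\ref{degen} yields $k_{\ell d}(V)\le3\ell\tau^2/p^2\le15\tau^2/p^2$, as required.

\subsection{Iteration}\label{subsec:3-6}
We put $a:=n\lceil2\log(2n)\rceil$ and $p_0:=\lceil\sqrt{30a}\rceil$. Let $p\ge p_0$ be a prime and $\ell\in\{4,5\}$. We claim that
$$h(\ell^ip,n)\le2^{1-2^i}a\qquad(i\ge0).$$
For $i=0$ this is Proposition~\ref{inpro1}. If it holds for $i$, then $2n+h(\ell^ip,n)\le2a<p^2$. So Proposition~\ref{inpro2} gives
$$h(\ell^{i+1}p,n)\le15\cdot2^{2-2^{i+1}}a^2/p^2\le2^{1-2^{i+1}}a.$$
Let $j$ be the least integer with $2^j>\log_2(2a)$. Since $h$ takes integer values, we obtain
\begin{equation}\label{zero}
h(4^jp,n)=h(5^jp,n)=0\qquad\text{for all primes }p\ge p_0.
\end{equation}
We have $2^j=O(\log n)$ and $p_0=O(\sqrt{n\log n})$. Taking $d=4^jp$ with a prime $p$ between $p_0$ and $2p_0$ proves (1) of Main Theorem~\ref{inmain}.

For (2) we use Vinogradov's theorem with almost equal summands \cite{MMS}: every sufficiently large odd integer $u$ is a sum of three primes, each within $u^{3/5}$ of $u/3$. A large even integer is a sum of two nearly equal odd integers. So there is an absolute constant $C_1\in\Z$ such that every integer $u\ge C_1p_0$ is a sum of primes which are at least $p_0$. As $4^j$ and $5^j$ are coprime, every integer
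$$d\ge(4^j+5^j)C_1p_0+20^j$$
can be written as $4^ju+5^ju'$ with integers $u,u'\ge C_1p_0$. Then $h(d,n)=0$ by (\ref{zero}) and Lemma~\ref{basic}~(2). Since $5^j\le(2^j)^{5/2}$, this threshold is $O(\sqrt n\,(\log n)^3)$. The last assertion of the theorem follows from (1) and Theorem~\ref{dm}~(2).

\subsection{Semi-invariants of quivers}
We consider a finite quiver with a dimension vector $\alpha$ and an integral weight $\theta$ such that $\sum_i\theta_i\alpha_i=0$. A representation $F$ of dimension $\alpha$ is $\theta$-semistable, in the sense of King \cite{Ki} up to the sign of $\theta$, if $\sum_i\theta_i\dim F'_i\le0$ for all subrepresentations $F'$.

\begin{coro}\label{quiver}
Put $n:=\sum_{\theta_i>0}\theta_i\alpha_i$, and assume $n\ge2$ and $d\ge C\sqrt n\,(\log n)^3$. For every $\theta$-semistable representation $F$ of dimension $\alpha$ there is a determinantal semi-invariant of weight $d\theta$ which does not vanish at $F$.
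\end{coro}
\begin{proof}
We put $V_0:=\bigoplus_{\theta_i>0}F_i\otimes\C^{\theta_i}$ and $V_1:=\bigoplus_{\theta_j<0}F_j\otimes\C^{-\theta_j}$. As maps we take the tensor products of $F(w)$ with matrix units, where $w$ is a path from $i$ to $j$ with $\theta_i>0>\theta_j$. Finitely many of these maps span all of them, and we keep only such a finite set.

Let $S\subset V$ be a submodule, and let $F'\subset F$ be generated by the components of the vectors in $S_0$. Then $S_0\subset\bigoplus F'_i\otimes\C^{\theta_i}$ and $S_1\supset\bigoplus F'_j\otimes\C^{-\theta_j}$. So $-c(S)\le\sum_i\theta_i\dim F_i'\le0$, and $V$ is semistable of size $n$. By Main Theorem~\ref{inmain}~(2) we have $\det V(X)\ne0$ for some tuple $X$ of $d\times d$ matrices. With $X$ and the paths fixed, this determinant is a semi-invariant of weight $d\theta$ as a function of the representation.
\end{proof}

\appendix
\section{Proof of Proposition~\ref{inpro1}}

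We prove the following statement on rectangular blow-ups.

\begin{prop}\label{rect}
Let $V\ne0$ be a Kronecker module with $\df V=0$, and put $n_0:=\dim V_0+\dim V_1$. Let $a'\ge a\ge1$ be integers with $a'-a>2\log n_0-2$. Then $V(X)$ is injective for a general tuple $X$ of $a'\times a$ matrices.
\end{prop}

It implies Proposition~\ref{inpro1} as follows. Let $V\ne0$ be semistable of size at most $n$, and put $t:=\lceil2\log(2n)\rceil$. If $d\le t$, then $h_d(V)\le tn$ trivially. Otherwise a general element of the $d$-th blow-up is injective on $V_0\otimes\C^{d-t}$, and again $h_d(V)\le tn$. We conclude by Lemma~\ref{basic}~(1).

\subsection{A lower bound for degrees}
Let $\E$ be a vector bundle on $\PP^1$, and let $z_1,z_1',\dots,z_g,z_g'$ be distinct points, where $g\ge2$. We fix isomorphisms of fibers $\rho_j\colon\E(z_j)\to\E(z'_j)$. Suppose that we are given a nonzero element
$$s=\sum_{\sigma\in\Z^g}s_\sigma t^\sigma\in H^0(\E)\otimes\C[t_1,\dots,t_g]$$
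such that
\begin{equation}\label{glue}
\rho_j\,s(z_j)=t_j\,s(z_j')\qquad(j=1,\dots,g).
\end{equation}
Let $\E'\subset\E$ be the subbundle generically spanned by the $s_\sigma$, and let $r$ be its rank. We call $j$ \emph{bad} if $\rho_j\E'(z_j)\ne\E'(z_j')$.

\begin{lemm}\label{degree}
We have $\deg\E'\ge gr-r\log r+\#\{\text{bad }j\}$.
\end{lemm}
\begin{proof}
We order $\Z^g$ lexicographically. Let $\Sigma$ be the set of $\sigma$ such that $s_\sigma$ is not in the span of the earlier coefficients at the generic point of $\PP^1$. Then $|\Sigma|=r$. We define $\Sigma(z)$ in the same way, using the values at a point $z$.

The coefficients define a flag of subbundles of $\E'$ whose successive quotients are line bundles indexed by $\Sigma$. The section $s_\sigma$ induces a nonzero section of the line bundle with index $\sigma$. It vanishes at every $z$ with $\sigma\notin\Sigma(z)$. Hence
$$\deg\E'\ge\sum_j\bigl(|\Sigma\setminus\Sigma(z_j)|+|\Sigma\setminus\Sigma(z'_j)|\bigr).$$

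Let $e_j$ be the $j$-th unit vector. By (\ref{glue}) we have $\Sigma(z_j)=\Sigma(z'_j)+e_j$. Let $r_j\le r$ be the common size of these two sets. If $r_j=r$, then the values of the $s_\sigma$ span both fibers of $\E'$, and so $j$ is not bad. We have
$$|\Sigma\cap\Sigma(z_j)|+|(\Sigma+e_j)\cap\Sigma(z_j)|\le r_j+|\Sigma\cap(\Sigma+e_j)|.$$
Therefore the $j$-th term of the sum above is at least $(r-r_j)+|\Sigma\setminus(\Sigma+e_j)|$.

Let $\Sigma_j$ be the projection of $\Sigma$ along $e_j$. Each line in the direction $e_j$ which meets $\Sigma$ contains a point of $\Sigma\setminus(\Sigma+e_j)$. So this set has at least $|\Sigma_j|$ elements. The Loomis--Whitney inequality \cite{LW} states that $\prod_j|\Sigma_j|\ge r^{g-1}$. Thus
$$\sum_j|\Sigma_j|\ge g\,r^{1-1/g}\ge gr-r\log r,$$
and the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{rect}}
Suppose that $V(X)$ is never injective for $a'\times a$ matrices. Then the same is true over every extension field of $\C$. For $x\in\C^m$ we define an automorphism of $V_0\oplus V_1$ by
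$$\rho_x(v,u):=(v,u+V(x)v).$$
We trivialize the bundles $\mo(k)=\mo(k\cdot\infty)$ on $\C\subset\PP^1$ in the standard way, and put
$$\E_0:=\bigl(V_0\otimes\mo(a-1)\bigr)\oplus\bigl(V_1\otimes\mo(-a'-1)\bigr).$$
For a subbundle $\E''\subset\E_0$ and a triple $(z,z',x)\in\C\times\C\times\C^m$ we consider the closed condition
\begin{equation}\label{compat}
\rho_x\,\E''(z)=\E''(z').
\end{equation}

We first choose the gluing data. The subbundles of $\E_0$ of degree at least $-n_0\log n_0$ are parametrized by a scheme of finite type, say of dimension $b_1$. We put $b_2:=n_0(a+\log n_0)$, and choose an integer $g>a'+b_1+b_2$ and $g$ general triples $(z_j,z_j',x_j)$. If a subbundle does not satisfy (\ref{compat}) identically, then (\ref{compat}) is a condition of positive codimension on a triple. So a dimension count gives the following. A subbundle in our family which satisfies (\ref{compat}) for more than $b_1$ of the chosen triples satisfies it for all triples.

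Next we construct a section. Let $F:=\C(t_1,\dots,t_g)$, and let $F[z]_{<k}$ be the space of polynomials of degree less than $k$. The map
$$\e_k\colon F[z]_{<k}\to F^g,\qquad\varphi\mapsto\bigl(\varphi(z_j)-t_j\varphi(z_j')\bigr)_j$$
has maximal rank, since this is so for $t_1=\dots=t_g=0$. Hence
$$X^i\colon\ker\e_{g+a}\to\coker\e_{g-a'},\qquad\varphi\mapsto\bigl(x_j^i\,\varphi(z_j)\bigr)_j$$
defines a tuple of $a'\times a$ matrices over $F$, where $x_j^i$ is the $i$-th coordinate of $x_j$. A nonzero vector in $\ker V(X)$ gives $0\ne v\in V_0\otimes F[z]_{<g+a}$ and $u\in V_1\otimes F[z]_{<g-a'}$ with
$$v(z_j)=t_jv(z_j'),\qquad u(z_j)+V(x_j)v(z_j)=t_ju(z_j')\qquad(j=1,\dots,g).$$
After clearing denominators, $s=(v,u)$ satisfies (\ref{glue}) for $\E=\E_0(g)$ and $\rho_j=\rho_{x_j}$. We put $\E'':=\E'(-g)\subset\E_0$. Lemma~\ref{degree} gives
\begin{equation}\label{low}
\deg\E''\ge-r\log r+\#\{\text{bad }j\}.
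\end{equation}

Thus $\E''$ belongs to our family. Since $\deg\E''\le n_0a$, at most $b_2$ indices are bad. So (\ref{compat}) holds for more than $b_1$ of the chosen triples, and hence for all triples. Taking $x=0$ we see that $H:=\E''(z)\subset V_0\oplus V_1$ does not depend on $z\in\C$. Moreover $H$ is stable under all $\rho_x$. Let $S_0$ be the projection of $H$ to $V_0$, and put $S_1:=H\cap V_1$. Then $(S_0,S_1)$ is a submodule of $V$. So we have $\dim S_0\le\dim S_1$ and $\dim S_0+\dim S_1=r$.

The bundle $\E''$ contains $S_1\otimes\mo(-a'-1)$, and the quotient is a subsheaf of full rank of $S_0\otimes\mo(a-1)$. Hence
$$\deg\E''\le-r+a\dim S_0-a'\dim S_1\le-r-(a'-a)r/2.$$
Comparing with (\ref{low}) we get $a'-a\le2\log r-2\le2\log n_0-2$. This contradicts our assumption, and Proposition~\ref{rect} is proved.

\begin{thebibliography}{MMS}

\bibitem[AKZ]{AKZ} K. Adiprasito, D. Kazhdan and T. Ziegler, \emph{On the Schmidt and analytic ranks for trilinear forms}, arXiv:2102.03659.

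\bibitem[CM]{CM} A. Cohen and G. Moshkovitz, \emph{Structure vs. randomness for bilinear maps}, arXiv:2102.04657.

\bibitem[DM]{DM} H. Derksen and V. Makam, \emph{Polynomial degree bounds for matrix semi-invariants}, Adv. Math. \textbf{310} (2017), 44--63; arXiv:1512.03393.

\bibitem[FR]{FR} M. Fortin and C. Reutenauer, \emph{Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank}, S\'em. Lothar. Combin. \textbf{52} (2004), B52f.

\bibitem[Hi]{Hi} H. Hirai, \emph{Computing the degree of determinants via discrete convex optimization on Euclidean buildings}, SIAM J. Appl. Algebra Geom. \textbf{3} (2019), 523--557.

\bibitem[HW]{HW} P. Hrube\v{s} and A. Wigderson, \emph{Non-commutative arithmetic circuits with division}, Theory Comput. \textbf{11} (2015), 357--393.

\bibitem[IQS]{IQS} G. Ivanyos, Y. Qiao and K. V. Subrahmanyam, \emph{Non-commutative Edmonds' problem and matrix semi-invariants}, Comput. Complexity \textbf{26} (2017), 717--763.

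\bibitem[Iw]{Iw} Y. Iwamasa, \emph{Blow-up size for the noncommutative rank of linear symbolic matrices with low-rank coefficients}, arXiv:2611.31963.

\bibitem[Ke]{Ke} G. R. Kempf, \emph{Instability in invariant theory}, Ann. of Math. (2) \textbf{108} (1978), 299--316.

\bibitem[Ki]{Ki} A. D. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. Oxford Ser. (2) \textbf{45} (1994), 515--530.

\bibitem[LW]{LW} L. H. Loomis and H. Whitney, \emph{An inequality related to the isoperimetric inequality}, Bull. Amer. Math. Soc. \textbf{55} (1949), 961--962.

\bibitem[MMS]{MMS} K. Matom\"aki, J. Maynard and X. Shao, \emph{Vinogradov's theorem with almost equal summands}, Proc. Lond. Math. Soc. (3) \textbf{115} (2017), 323--347.

\bibitem[Me]{Me} R. Meshulam, \emph{An uncertainty inequality for finite abelian groups}, European J. Combin. \textbf{27} (2006), 63--67; arXiv:math/0312407.

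\bibitem[Ra]{Ra} M. Raynaud, \emph{Sections des fibr\'es vectoriels sur une courbe}, Bull. Soc. Math. France \textbf{110} (1982), 103--125.

\bibitem[Ta]{Ta} T. Tao, \emph{An uncertainty principle for cyclic groups of prime order}, Math. Res. Lett. \textbf{12} (2005), 121--127.

\end{thebibliography}

\end{document}
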